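# The maximal regularity of a stable rank 2 vector bundle on $\mathbb P^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a normalized stable rank 2 vector bundle on $\mathbb P^3$ is $(2c_2-1)$-regular. A refined bound holds for all Chern classes and is attained for asymptotically half of them. For every sufficiently large $c_2$, and for both values of $c_1$, we determine the maximal regularity exactly. This follows from a structure theorem: when $c_2$ is large, regularity at least $(3/2+\eta)c_2$ is always computed by a jumping line. The constant $3/2$ is optimal.

## Introduction

Throughout, $E$ is a stable rank 2 vector bundle on $\mathbb P^3$, over an algebraically closed field of characteristic 0, with $c_1\in\{0,-1\}$. The module $H^1_*(E)$ has finite length. In negative degrees its Hilbert function is encoded by the spectrum of Barth and Elencwajg [BE] and Hartshorne [H2, §7], on which Coandă [Co] has recently found new restrictions. The symmetry and connectedness of the spectrum give a sharp bound for the lower end of the module:

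**(1)** $H^1(E(t))=0$ for $t<-(c_2+1)/2$.

This paper concerns the upper end, which the spectrum does not determine. Bounding it amounts to bounding the Castelnuovo–Mumford regularity $\operatorname{reg}E$. Explicit bounds go back to Hartshorne [H1, §8] and, in arbitrary rank, to Elencwajg and Forster [EF]; see also [CGN]. The published general bounds known to us grow at least quadratically with $c_2$.

Let $\nu(E)$ be the least integer $\nu$ such that $E_L(\nu)$ is globally generated for every line $L$. Clearly $\nu(E)\le\operatorname{reg}E$. Define integers $d$, $m\ge 1$, $r$ and $R$ by
$$d:=c_2+c_1+1=m(m+1)+r,\quad 0\le r\le 2m+1,\qquad R:=c_2+m(m-1-c_1).$$
Put $R':=R-1$ if $r=1$, and $R':=R$ otherwise. Notice that $R=2c_2-O(\sqrt{c_2})$. Recall that $c_2\geq 1$, and that $c_2$ is even if $c_1=-1$. We show, in Theorem 3.5 and Proposition A.1, that:

**(2)** *One always has $\operatorname{reg}E\le R+\lfloor r/m\rfloor\le 2c_2-1$.*

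**(3)** *For all such Chern classes there is a stable bundle with $\nu(E)\ge R'$.*

Thus (2) is optimal whenever $r<m$ and $r\neq1$. Theorem 4.2 explains where high regularity comes from, and Corollary 4.3 closes the remaining gap for large $c_2$:

**(4)** *Let $\eta>0$. If $c_2$ is large in terms of $\eta$ and $\operatorname{reg}E\ge(3/2+\eta)c_2$, then $\operatorname{reg}E=\nu(E)$.*

**(5)** *For every sufficiently large $c_2$, the maximum of $\operatorname{reg}E$ is exactly $R'$.*

These statements are analogues, for bundles, of the theorems of Gruson, Lazarsfeld and Peskine [GLP] on the regularity of curves and extremal secant lines. We have not made the threshold in (5) explicit. Some threshold is necessary (Example 4.4).

The proof has three steps. In Section 1 we show that $E(c_2-c_1)$ is globally generated away from the points through which every line jumps. All curves of such points are multiple components of the zero scheme of a single section. In Section 2 we use Green's crystallization principle to show that cohomology beyond degree about $3c_2/2$ is detected by a quotient of small degree supported on these curves. In Section 3 we bound that quotient by a variant of Hartshorne's reduction step [H2, §9], with cones in place of unstable planes.

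Several ingredients have precedents. Lemma 1.2 is related to a result of Vallès [Va] on pencils of unstable planes. Lemma 1.3 extends the restriction theorem of Ellia and Gruson [EG] to all twists, and shares their idea of forcing highly jumping lines into one plane. The order of jumping lines was bounded by Chang [Ch]. Since we need its exact maximum for each $c_2$, Appendix A gives a self-contained treatment, for which we claim no priority. The examples there were suggested by the syzygies of Caviglia's ideals [Ca].

**Notation.** (i) Put $\varepsilon:=-c_1/2$ and let $\mathcal E:=E(\varepsilon)$ be the formal twist with $c_1=0$. Thus $\mathcal E(t)$ is an actual bundle for $t\in\varepsilon+\mathbb Z$. Subquotients of $\mathcal E$ are twisted in the same way. We put
$$n:=c_2-\varepsilon^2,\quad e:=c_2+\varepsilon,\quad \rho:=\lceil c_2/2\rceil+\varepsilon,\quad \tau:=\max\{t\mid H^1(\mathcal E(t))\ne0\}.$$
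Then $c_2(\mathcal E(t))=n+t^2$, and $\chi(\mathcal E_H(t))=(t+1)(t+2)-n$ for a plane $H$.

(ii) A line $L$ has *order* $k\ge\varepsilon$ if $\mathcal E_L\simeq\mathcal O_L(k)\oplus\mathcal O_L(-k)$. It is *jumping* if $k>\varepsilon$. By the Grauert–Mülich theorem, a general line is not jumping.

(iii) For an integral curve $C$, $\mathfrak m_C$ is the maximal ideal of the local ring of $\mathbb P^3$ at its generic point. The *degree* of a 1-dimensional sheaf is the leading coefficient of its Hilbert polynomial.

(iv) The null correlation bundle is 1-regular, so in proving upper bounds we assume $c_2\ge2$. Then $E_H$ is stable for a general plane $H$ [Ba]. We may also assume that the ground field is uncountable.

## 1. Preliminaries on lines and planes

We first construct sections of $\mathcal E(e)$, and then bound the cohomology of a general plane section.

**Lemma 1.1.** *If $L$ is not a jumping line, then $H^0(\mathcal E(e))\to H^0(\mathcal E_L(e))$ is surjective.*

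*Proof.* Blow up a point $q\in L$. Let $\Sigma$ be the exceptional divisor and $\pi$ the projection to $\mathbb P^2$. The sheaf $G:=\pi_*\mathcal E(\varepsilon)$ is reflexive, hence locally free, of rank $2+2\varepsilon$. Its fibre at $[L]$ is $H^0(\mathcal E_L(\varepsilon))$. Write $\det G=\mathcal O(-w)$.

A general line $\Lambda\subset\mathbb P^2$ corresponds to a plane $H$. The first direct image over $\Lambda$ has finite length, so $\chi(G_\Lambda)\ge\chi(\mathcal E_H(\varepsilon))$. This means that $w\le c_2-2\varepsilon$.

If $\varepsilon=0$, restriction to $\Sigma$ gives a map $G\to2\mathcal O$ which is bijective at $[L]$. Hence $G^\vee\simeq G(w)$ is globally generated at $[L]$.

If $\varepsilon=1/2$, restriction to $2\Sigma$ gives a map $G\to2\mathcal O\oplus2\mathcal O(1)$. On the fibre at $[L]$ it is injective, and its first component has rank 2. So $G^\vee$ is generated at $[L]$ by two sections of $G^\vee$ and one of $G^\vee(1)$. Hence $(\bigwedge^2G^\vee)(1)\simeq G(w+1)$ is globally generated there.

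In both cases $G(c_2)$ is globally generated at $[L]$. The image of $H^0(\mathcal E(e))$ therefore contains $l_q^{c_2}H^0(\mathcal E_L(\varepsilon))$, where $l_q$ is an equation of $q$ on $L$. As $q$ varies, the powers $l_q^{c_2}$ span $H^0(\mathcal O_L(c_2))$. ∎

Call a point *bad* if every line through it is jumping. The bad points form a closed set of dimension at most 1, outside which $\mathcal E(e)$ is globally generated. Its 1-dimensional irreducible components are the *bad curves*.

**Lemma 1.2.** *If bad curves exist, there are $c\ge1-\varepsilon$ and $s\in H^0(\mathcal E(c))$, vanishing in codimension 2, such that $s$ vanishes to order at least $c+\varepsilon+1$ along every bad curve.*

*Proof.* For a section $s$ of $\mathcal E(c)$, call $\operatorname{ord}_ps-c$ its *excess* at $p$. Dividing $s$ by a form does not decrease the excess.

Suppose the general line through a bad point $p$ has order $k\ge1+\varepsilon$. Under projection from $p$, the direct image of $\mathcal E(-k)$ is non-zero. A section of some twist of it gives a section of some $\mathcal E(c)$ with excess at least $k$ at $p$.

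Let $C$ be a bad curve. One value of $c$ works for infinitely many of its points. So there is a one-parameter family $(p_t,s_t)$, with $p_t$ dense in $C$, such that $s_t\in H^0(\mathcal E(c))$ has excess at least $1+\varepsilon$ at $p_t$. The form $s_t\wedge\frac{d}{dt}s_t$ has degree $2c$ and order at least $2c+1$ at $p_t$, hence is zero. Consequently all the $s_t$ are multiples of one section $s_C$ vanishing in codimension 2. It has excess at least $1+\varepsilon$ along $C$.

Let $C'$ be another bad curve, and let $c,c'$ be the degrees of $s_C,s_{C'}$. The form $s_C\wedge s_{C'}$ has degree $c+c'$. If $C$ meets $C'$, its order at a common point exceeds its degree. If not, it vanishes on every line joining $C$ to $C'$, and these lines cover $\mathbb P^3$. In both cases it is zero, so $s_C$ and $s_{C'}$ are proportional. Stability gives $c>0$. ∎

**Lemma 1.3.** *Let $H$ be a general plane and $u_j:=h^1(\mathcal E_H(j))$. Then $u_j\le\max(0,c_2-2j-2)$ for $j\ge\varepsilon-1$.*

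*Proof.* Equality holds for $j=\varepsilon-1$, by Riemann–Roch. Let $L\subset H$ be a general line and let $C_j$ be the cokernel of $H^0(\mathcal E_H(j))\to H^0(\mathcal E_L(j))$. Put $V:=H^0(\mathcal O_L(1))$. For $j\ge\varepsilon$ one has $\dim C_j=u_{j-1}-u_j$ and $C_{j+1}=VC_j$. In particular $C_j\ne0$ if $u_j>0$.

There is nothing to prove unless $\dim C_j=1$ and $u_j>0$ for some $j\ge\varepsilon$. Take the first such $j$. By stability, $j\ne0$.

We claim that $C_j=VC_{j-1}$. Only $j=1/2$ needs an argument. In that case $h^0(\mathcal E_H(1/2))=2$, and the determinant of two independent sections is a non-zero linear form, by stability. Their restrictions to the general line $L$ therefore do not span $VH^0(\mathcal E_L(-1/2))$, which proves the claim.

Thus $C_j=lC_{j-1}$ for some $l\in V$, whence $C_{i+1}=lC_i$ for $i\ge j$. From $u_{j-1}$ on, the sequence decreases by exactly 1 until it vanishes. So $u_{k-3}=2$ and $u_{k-2}=1$ for some $k\ge2+\varepsilon$, and
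$$u_i\le\max(c_2-2i-2,\ k-1-i)\quad\text{for }\varepsilon-1\le i\le k-2 .$$
It suffices to show that $2k\le c_2+1$.

Some non-zero linear form on $H$ annihilates $H^1(\mathcal E_H(k-3))$. The line it defines has order exactly $k$, since $u_{k-2}\neq0=u_{k-1}$. Hence there is an irreducible family $B$ of lines of order $k$ such that a general plane contains a member of $B$. In particular $\dim B\ge2$.

**Claim.** *The lines of $B$ do not sweep out a dense subset of $\mathbb P^3$.*

*Proof of the claim.* Suppose they do, and take a general pair $\ell\subset H$ with $\ell\in B$. Let $\sigma$ span $H^0(\mathcal E_\ell(-k))$. The obstruction to extending $\sigma$ to the first infinitesimal neighbourhood of $\ell$ is a pair $\xi_1,\xi_2\in H^1(\mathcal E_\ell(-k-1))$.

Since $\sigma$ deforms along $B$, every tangent vector $(v_1,v_2)\in H^0(2\mathcal O_\ell(1))$ to $B$ satisfies $v_1\xi_1+v_2\xi_2=0$. By generic smoothness, two such vectors have non-zero determinant $g$. Then $g\xi_1=g\xi_2=0$, so $g\sigma$ extends to the double line $2\ell\subset H$. Therefore
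$$h^0(\mathcal E_{2\ell}(2-k))\ge h^0(\mathcal E_\ell(1-k))+1=3 .$$
As $H^0(\mathcal E_H(2-k))=0$, this space embeds into $H^1(\mathcal E_H(-k))$. The latter has dimension $u_{k-3}=2$, a contradiction. ◊

So $B$ is dense in the family of lines of a plane $H_0$. By Grauert–Mülich, $\mathcal E_{H_0}$ is unstable and $H^0(\mathcal E_{H_0}(-k))\ne0$. Hence $H^1(\mathcal E(-k-1))\ne0$, and (1) gives $2k\le c_2$. ∎

For a general plane $H$, of equation $h=0$, put
$$\theta(i):=\dim\operatorname{Coker}\big(H^0(\mathcal E(i))\to H^0(\mathcal E_H(i))\big).$$
This is also the dimension of the kernel of $h\colon H^1(\mathcal E(i-1))\to H^1(\mathcal E(i))$.

**Corollary 1.4.** (a) *$u_j=0$ for $j\ge\rho-1$, and $\operatorname{reg}E\le\max(\tau+2,\rho)+\varepsilon$.*

(b) *$H^0(\mathcal E(\rho+1))\ne0$.*

(c) *$\sum_i\theta(i)\le\lfloor(c_2+1)^2/4\rfloor$. Equality forces equality in Lemma 1.3 for all $j\ge\varepsilon-1$.*

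*Proof.* The vanishing of $u_j$ follows from Lemma 1.3, and implies $H^2(\mathcal E(t))=0$ for $t\ge\rho-2$. This gives (a). It also gives (b), because $3\chi(\mathcal E(t))=(t+2)((t+2)^2-1-3n)$ is positive for $t=\rho+1$.

The kernel and cokernel of $h$ on $H^1_*(E)$ have the same length. By duality, so does its kernel on $H^2_*(E)$. Hence $\sum\theta(i)=\frac12\sum u_j$. Now sum the bounds of Lemma 1.3, using $u_j=u_{-3-j}$ and, if $c_1=-1$, $u_{-3/2}=c_2$. ∎

## 2. Regularity and initial ideals

We show here that cohomology in high degree is detected on the bad curves. We use the standard properties of generic initial ideals for the reverse lexicographic order [BS], [Gr]. In characteristic 0, $\operatorname{gin}I$ is strongly stable, and $\operatorname{reg}I$ is the largest degree of its minimal generators.

We also use the *crystallization principle* [Gr, Prop. 2.28]: if $I$ is generated in degrees $\le t$ and $\operatorname{gin}I$ has no minimal generator of degree $t+1$, then it has none of higher degree.

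**Proposition 2.1.** *Put $\lambda:=\tau+2-e$ and $\beta:=\lfloor c_2/2\rfloor$. One of the following holds.*

(a) *$\mathcal E$ has a quotient $Q$, supported on bad points, with $\deg Q\le\lambda$ and $H^1(Q(\tau))\ne0$.*

(b) *$\lambda\le\beta$. Moreover, if $\lambda=c_2/2$, then $\theta(i)=0$ for $i<\rho$ and equality holds in Lemma 1.3.*

*Proof.* We may assume $\lambda\ge\beta$. Let $\gamma$ be minimal with $H^0(\mathcal E(\gamma))\ne0$, so that $\gamma\le\rho+1\le e$. A section gives an exact sequence
$$0\to\mathcal O(-\gamma)\to\mathcal E\to\mathcal I(\gamma)\to0,$$
where $\mathcal I$ is the ideal sheaf of a curve. Let $I$ be its saturated ideal, in generic coordinates $T_0>\dots>T_3$, and let $J:=\operatorname{in}I$. The generators of $J$ do not involve $T_3$.

Let $\Gamma$ be the section of the curve by $T_3=0$. Its initial ideal is generated by the set $U$ of monomials $u$ in $T_0,T_1$ such that $uT_2^j\in J$ for some $j$. For $u\in U$ put
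$$|u|:=\deg u-\gamma,\qquad w(u):=\min\{|u|+j\mid uT_2^j\in J\}.$$
Comparing the ideal of $\Gamma$ with the image of $I$ gives
$$\theta(i)=\operatorname{card}\{u\in U\mid |u|\le i<w(u)\}.$$

By Lemma 1.1, $J$ contains every monomial in $T_0,T_1$ of degree $e+\gamma$. Only monomials with $|u|\le e-1$ contribute to $\theta$, so $\theta$ is non-increasing from $e-1$ on.

**Claim.** *$\theta(i)\ge\min(i-\rho+1,\theta(e))$ for $\rho\le i\le e$.*

*Proof of the claim.* If every $u$ counted by $\theta(e)$ has $|u|\le i$, then $\theta(i)\ge\theta(e)$. Otherwise take such a $u$ with $|u|>i$. The ideal of $\Gamma$ is $(\rho+\gamma)$-regular, by Corollary 1.4(a) and $\gamma\le\rho+1$. So $u$ has divisors $u'\in U$ with $|u'|=\rho,\dots,i$. By strong stability, $w(u')\le e$ would imply $w(u)\le e$. Hence all these divisors are counted by $\theta(i)$. ◊

*Case 1: $\theta(t)=\theta(t+1)\le\lambda$ for some $t$ with $e\le t\le\tau$.* Then $J$ has no minimal generator of degree $t+\gamma+1$. Let $I'$ and $J'$ be generated by the elements of $I$ and $J$ of degree $\le t+\gamma$. By crystallization, $\operatorname{gin}I'=J'$ and $I'$ is $(t+\gamma)$-regular.

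Put $Q:=(\mathcal I/\widetilde{I'})(\gamma)$. It is supported on bad points because $t\geq e$. By the regularity of $I'$, the space $H^1(\mathcal E(\tau))$ injects into $H^1(Q(\tau))$.

The degree of $Q$ is the number of monomials $uT_2^j\in J\setminus J'$ of a given large degree, with $u\in U$. For these, $|u|<e$ and $w(u)>t$. So $\deg Q\le\theta(t)$, and (a) holds.

*Case 2: there is no such $t$.* Since $\theta(\tau+1)\ge1$, descending induction gives $\theta(i)\ge\tau+2-i$ for $e\le i\le\tau+1$. Also $\theta(e-1)\ge\theta(e)\geq\lambda$. Apply the Claim for $\rho\le i\le e-2$, noting that $e-\rho=\beta$:
$$\sum_{i\ge\rho}\theta(i)\ge\frac{\beta(\beta-1)}2+\lambda+\frac{\lambda(\lambda+1)}2 .$$
For $\lambda\ge\beta+1$ the right side exceeds $(\beta+1)^2$, contradicting Corollary 1.4(c). For $\lambda=\beta=c_2/2$ it equals the bound in that corollary. This proves (b). ∎

## 3. Regularity and multiple structures on space curves, I

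In this section we bound $\tau$ in case (a) of Proposition 2.1 and deduce the general regularity bound. Until Theorem 3.5 we assume that bad curves exist. We fix $s$ and $c$ as in Lemma 1.2. The zero scheme of $s$ has degree $n+c^2$.

Let $\mathcal F\subseteq\mathcal E$ be a rank 2 reflexive subsheaf containing the image of $s$, with $c_1(\mathcal F)=-a$. Then $\mathcal F/\mathcal O(-c)\simeq\mathcal I_X(c-a)$, where $X$ is a generically complete intersection curve of degree $c_2(\mathcal F(c))$.

Let $C$ be a reduced irreducible component of $X$, of degree $\delta$, with normalization $\tilde C$. Let $\mu$ be the $\mathfrak m_C$-adic order of $\mathcal I_X$. The length of $X$ at the generic point of $C$ is at least $\mu^2$. Put
$$\kappa:=\mu-c,\qquad b:=\deg X+\mu(\kappa+a-c).$$

Let $S$ be the cone over $C$ with general vertex $q$. It has degree $\delta$, is generically smooth along $C$, and contains no other component of $X$. Let $\pi\colon\tilde S\to S$ be its resolution by a ruled surface over $\tilde C$. The natural section $\tilde C\subset\tilde S$ is a divisor of $\mathcal O_{\tilde S}(1)$, and
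$$\mathcal I_X\mathcal O_{\tilde S}=\mathcal I_Z(-\mu\tilde C)$$
with $Z$ finite.

Filter $\mathcal I_Z$ by the order of vanishing along $\tilde C$. The $l$-th graded piece is a subsheaf of $\mathcal O_{\tilde C}(-l)$, of colength $z_l$, say. One has $z_0\ge z_1\ge\cdots$ and $\sum z_l=\operatorname{length}Z$.

**Lemma 3.1.** *Assume $\kappa\ge0$.*

(a) *$\operatorname{length}Z\le\delta b$.*

(b) *A line bundle on $\tilde C$ receiving a non-zero map from $\mathcal F$ has degree at least $-\delta(\kappa+a+b)$.*

(c) *Either $X$ has length at least $\mu(\mu+1)$ at the generic point of $C$, or $2z_0\le\delta(b-2\kappa-a)$.*

*Proof.* The sheaf $\mathcal F$ has homological dimension at most 1 and finitely many singular points. So $\pi^*\mathcal F$ is torsion free, and its Chern classes are pulled back from $\mathbb P^3$. We get an exact sequence
$$0\to\mathcal I_W(\kappa)\to\pi^*\mathcal F\to\mathcal I_Z(-\kappa-a)\to0\tag{3.1}$$
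with $W$ finite. Computing $c_2$ gives $\operatorname{length}Z+\operatorname{length}W=\delta b$, hence (a).

A map as in (b) is either non-zero on $\mathcal I_W(\kappa)$ or factors through $\mathcal I_Z(-\kappa-a)$. Accordingly, the degree is at least $\delta\kappa-\operatorname{length}W$ or at least $-\delta(\kappa+a)-\operatorname{length}Z$. This proves (b).

For (c), consider the degree $\mu$ parts of two generators of $\mathcal I_X$ at the generic point of $C$. They are binary forms over the function field of $C$. If they are linearly dependent, one generator can be taken of order at least $\mu+1$, and the first alternative holds.

Suppose they are independent. The sequence (3.1) gives a quotient of $\mathcal F_{\tilde C}$ of degree $-\delta(\kappa+a)-z_0$. Generically it is obtained by evaluating the two forms on the normal direction pointing to $q$. A second general vertex gives a quotient of the same degree with a different generic kernel. This second map is non-zero on $\mathcal I_W(\kappa)$, so
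$$\operatorname{length}W\ge z_0+\delta(2\kappa+a).$$
Adding $\operatorname{length}Z\ge z_0$ gives the second alternative. ∎

**Definition 3.2.** Among the quotients in Proposition 2.1(a), choose one of least degree and divide it by its 0-dimensional torsion. We call the result $Q$ a *minimal quotient*. By minimality,
$$H^1(Q'(\tau))\ne0\quad\text{for every non-zero subsheaf }Q'\subseteq Q.\tag{3.2}$$
For each component $C$ of the support of $Q'$, let $N_C$ be the least integer such that $\mathfrak m_C^{N_C}$ annihilates the stalk of $Q'$ at the generic point of $C$. Put
$$\operatorname{nil}Q':=\sum_C N_C\deg C\le\deg Q'.$$

The equations of cones over $C$ generate $\mathfrak m_C$. So a product of fewer than $N_C$ general ones does not annihilate that stalk.

**Lemma 3.3.** *For $Q'$ and $C$ as above, there is a non-zero map $Q'\to\mathcal O_C(\operatorname{nil}Q'-3-\tau)$.*

*Proof.* Let $g$ be the product of the equations of $N_C-1$ general cones over $C$ and of $N_{C'}$ general cones over each other component $C'$. Its degree is $\operatorname{nil}Q'-\delta$, where $\delta=\deg C$.

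The image $P$ of $g\colon Q'(-\deg g)\to Q'$ is non-zero, and by purity it is an $\mathcal O_C$-module. By (3.2) and duality there is a non-zero map $P(\tau)\to\omega_C$. A birational projection of $C$ to a plane identifies $\omega_C$ with the conductor twisted by $\delta-3$. In particular $\omega_C\subseteq\mathcal O_C(\delta-3)$. ∎

Define
$$\Phi(x):=c_2+x(x-1-c_1)+\frac{d-x(x+1)}x .$$

**Proposition 3.4.** *If $Q$ is a minimal quotient, there is an integer $x$ with $2\le x\le m$ such that*
$$\tau+2+\varepsilon\le\Phi(x)\qquad\text{and}\qquad\operatorname{nil}Q\le\frac{2c_2}{x-1}.$$

*Proof.* We construct subsheaves $\mathcal E=\mathcal F_0\supset\dots\supset\mathcal F_M$ of the above type, with curves $X_i$ and $c_1(\mathcal F_i)=-a_i$.

Given $\mathcal F_i$, choose a bad curve $C_i$, of degree $\delta_i$, along which $X_i$ has the largest order $\mu_i$. Stop if $\mu_i\le c+\varepsilon$. Otherwise take a general cone $S_i=\{f_i=0\}$ over $C_i$ and put
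$$\mathcal M_i:=\mathcal I_{X_i}\mathcal O_{S_i}(c-a_i),\qquad\mathcal F_{i+1}:=\operatorname{Ker}(\mathcal F_i\to\mathcal M_i).$$
The kernel is reflexive because $\mathcal M_i$ is torsion free on $S_i$. One has
$$\mathcal I_{X_{i+1}}=(\mathcal I_{X_i}:f_i),\qquad a_{i+1}=a_i+\delta_i,\qquad\deg X_{i+1}=\deg X_i-\delta_i\mu_i .$$

The order along $C_i$ drops by 0 or 1, and the other orders are unchanged. So the $\mu_i$ are non-increasing and the process stops. At the end, $X_M$ has order exactly $c+\varepsilon$ along every bad curve. If $X_i$ has order $\mu=\kappa+c$ along a bad curve, then
$$b=n+\kappa^2-\sum_{j<i}\delta_j(\mu_j-\mu).\tag{3.3}$$
Let $Q_i$ be the image of $\mathcal F_i$ in $Q$. We use repeatedly that $\tau+2\ge e+\deg Q$.

**Claim 1.** *$Q_M=0$.*

*Proof of Claim 1.* For $\mathcal F_M$ and any bad curve, $\kappa=\varepsilon$ and (3.3) gives $\kappa+a_M+b\le e$. If $Q_M\ne0$, Lemmas 3.3 and 3.1(b) give $\deg Q-3-\tau\ge-e$, a contradiction. ◊

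Let $i$ be the last index with $Q_i\ne0$. We drop it from $C_i,S_i,\mathcal M_i,\delta_i,\mu_i,a_i$. Now $\kappa\ge1+\varepsilon$, $\mu\ge2$ and $b\le n+\kappa^2$. From $n+c^2\ge\mu a+\deg X_i\ge\mu a+\delta\mu^2$ we get
$$n\ge a+\kappa^2+2(\delta-1).\tag{3.4}$$

**Claim 2.** *There is an $l\ge0$ with $l+\delta\le\deg Q$ and*
$$\tau+2\le\kappa+a+l+z_l/\delta+2(\delta-1).$$

*Proof of Claim 2.* The sheaf $Q_i$ is a quotient of $\mathcal M$ supported on $C$. Let $\mathcal M^{(l)}\subseteq\mathcal M$ consist of the sections of order at least $\mu+l$ along $C$. Take the last $l$ for which its image in $Q_i$ is non-zero. Then $\delta(l+1)\le\deg Q$. The image is a quotient of $P:=\mathcal M^{(l)}/\mathcal M^{(l+1)}$, so $H^1(P(\tau))\ne0$ by (3.2).

A general partial derivative of the equation of $S$ has degree $\delta-1$, lies in the conductor of $S$, and is not identically zero on $C$. Let $\tilde P$ be the $l$-th graded piece of $\mathcal I_Z(-\kappa-a)$. Multiplication by the derivative embeds $\pi_*\tilde P(1-\delta)$ into $P$, with cokernel of finite length. Hence $H^1(\tilde P(\tau+1-\delta))\ne0$, and
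$$\delta(\tau+1-\delta-\kappa-a-l)-z_l\le2g(\tilde C)-2\le\delta(\delta-3).\qquad◊$$

If $z_l<\delta$, the term $z_l/\delta$ in Claim 2 can be dropped, since $\tau-\kappa$ is an integer. Then (3.4) gives $\tau+2\le n+l<e+\deg Q$, which is impossible.

If the second alternative of Lemma 3.1(c) holds, then (3.4) gives
$$\kappa+a+z_l/\delta\le(a+b)/2\le n-(\delta-1).$$
Then $\tau+2\le n+l+\delta-1<e+\deg Q$, which is again impossible.

So $z_l\ge\delta$ and $\deg X_i\ge\delta\mu(\mu+1)$. The first inequality gives $l+z_l/\delta\le(l+1)z_l/\delta\le b$. The second gives
$$0\le a+2(\delta-1)\le\frac{n+c^2-\mu(\mu+1)}{\mu}.$$
Substituting in Claim 2,
$$\tau+2\le n+\kappa^2+\kappa+\frac{n-\kappa^2-\kappa-c(2\kappa+1)}{\kappa+c}.$$

The numerator is nonnegative, and replacing $c$ by $1-\varepsilon$ decreases neither it nor the fraction. Put $x:=\kappa+1-\varepsilon\geq 2$. After this replacement the numerator is $d-x(x+1)$, so $x\le m$. Since
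$$n+\kappa^2+\kappa+\varepsilon=c_2+x(x-1-c_1),\tag{3.5}$$
we obtain $\tau+2+\varepsilon\le\Phi(x)$.

Finally, $f_0\cdots f_i$ annihilates $Q$. The cones being general, this gives
$$\operatorname{nil}Q\le a_{i+1}\le(n+c^2)/\mu\le n/\kappa+c\le2n/\kappa ,$$
where the last step uses $c(2\kappa+1)\le n$. ∎

**Theorem 3.5.** *Every stable rank 2 vector bundle on $\mathbb P^3$ with $c_1\in\{0,-1\}$ satisfies*
$$\operatorname{reg}E\le R+\lfloor r/m\rfloor\le2c_2-1 .$$

*Proof.* The second inequality follows from $R+r=2c_2+1+c_1-m(2+c_1)$. Since $\rho+\varepsilon\le R$ and $\Phi(m)=R+r/m$, it suffices to show that $\tau+2+\varepsilon\le\Phi(m)$.

The function $\Phi$ is convex, and
$$\Phi(m)-\Phi(2)=(m-2)\Big(m-c_1-\frac d{2m}\Big).$$
As $m(m+1)\le d\le m^2+3m+1$, this is negative only for $(c_1,c_2)=(-1,2)$ and $(0,18)$. In the latter case both values have integer part 26. This settles case (a) of Proposition 2.1, by Proposition 3.4.

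In case (b), $\tau+2+\varepsilon=c_2-c_1+\lambda$ with $\lambda\le\lfloor c_2/2\rfloor$. One has $\Phi(2)=(3c_2-1)/2$ if $c_1=0$, and $\Phi(2)=3c_2/2+1$ if $c_1=-1$. For $(c_1,c_2)=(0,2)$ one has $\Phi(m)=3$. It therefore remains to exclude $\lambda=c_2/2$ in two situations.

*Suppose $c_1=-1$ and $c_2=2$.* Then $\theta(1/2)=0$ and $h^0(E(1))=h^0(E_H(1))=2$. A section of $E(1)$ vanishes on a plane curve, so $E$ splits. This is absurd.

*Suppose $c_1=0$ and $c_2\ge4$ is even.* Then $\theta(1)=0$ and $u_1=c_2-4$, so $h^0(E(1))=2$. By [Co, Lemma 4.1], the zero scheme of a section of $E(1)$ is a divisor of type $(d,0)$ on a smooth quadric, or a double structure on a plane curve. Its degree $d$ is odd, so the former holds. Then $H^1(E(t))=0$ for $t\ge c_2-1$, whence $\lambda\le0$, a contradiction. ∎

## 4. Regularity and multiple structures on space curves, II

We now examine the minimal quotient when the regularity is well above $3c_2/2$. The following lemma is proved in Appendix B.

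**Lemma 4.1.** *Let $D$ be a planar double structure on a bad line $L$, and assume $c^2\le2n$. Suppose $\mathcal E$ has a quotient which is a generically invertible $\mathcal O_D$-module and an extension of two line bundles on $L$ of degree at most $-t$, where $t>c+1$. Then $t\le3n/2+\sqrt n+1$.*

**Theorem 4.2.** *For every $\eta>0$ there is a $c_2(\eta)$ such that, if $c_2\ge c_2(\eta)$ and $\operatorname{reg}E\ge(3/2+\eta)c_2$, then $\operatorname{reg}E=\nu(E)$.*

*Proof.* All implied constants depend only on $\eta$. For large $c_2$ we have $\operatorname{reg}E=\tau+2+\varepsilon$, and case (a) of Proposition 2.1 holds. Let $Q$ be a minimal quotient. Since $\Phi(x)\le c_2+x^2+d/2$ for $x\ge2$, Proposition 3.4 gives $x^2\ge\eta c_2-O(1)$. Hence
$$N:=\operatorname{nil}Q=O(\sqrt n).$$

**Claim 1.** *$Q$ is supported on a single line $L$.*

*Proof of Claim 1.* Let $s$ have order $\kappa_C+c$ along a component $C$ of the support. From $\sum(\kappa_C+c)^2\deg C\le n+c^2$ we get $\sum\kappa_C^2\deg C\le n$. Lemmas 3.3 and 3.1(b), applied to $\mathcal F=\mathcal E$, give
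$$\tau+3-N\le n+\kappa_C^2+\kappa_C .$$
So $\kappa_C^2>n/2$ for every $C$. There is thus only one component, and it has degree 1. ◊

Put $\kappa:=\kappa_L$. As $2\kappa c\le n$, we have $c^2\le n/2$.

The subsheaf of $Q$ annihilated by $\mathcal I_L$ is a vector bundle on $L$. By (3.2), its summands have degree at most $-\tau-2$. Any non-zero section of a twist of $Q$ is carried to a non-zero section of this subsheaf by a form of degree less than $N$. Therefore
$$H^0(Q(\tau+2-N))=0.\tag{4.1}$$

**Claim 2.** *If $h=0$ is a general plane $H\supset L$, then $Q/hQ$ has degree 1.*

*Proof of Claim 2.* Let $o$ be that degree. The kernel $K\subseteq Q$ of multiplication by $h$ also has degree $o$, and $\deg Q\le No$. By (4.1),
$$\chi((Q/hQ)(\tau))=\deg Q+\chi(K(\tau-1))\le2No .$$

On the other hand, $Q/hQ$ is a quotient of $\mathcal E_H$. The latter is an extension of $\mathcal I_Z(-\kappa)$ by $\mathcal O_H(\kappa)$, with $Z$ of length $n+\kappa^2\le2n$. For the divisor $jL\subset H$ one has $\chi(\mathcal O_{jL}(t))\ge j(t-j)$, and only values $j\le N$ occur here. It follows that
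$$\chi((Q/hQ)(\tau))\ge o(\tau-\kappa-N)-2n .$$
Thus $o(\tau-O(\sqrt n))\le2n$, and $o=1$. ◊

By Claim 2, at the generic point of $L$ we have $Q\simeq\mathcal O/(y,h^N)$, where $(y,h)=\mathfrak m_L$. The saturations of the subsheaves $\mathcal I_L^jQ$ filter $Q$. The graded pieces are line bundles $P_0,\dots,P_{N-1}$ on $L$, and $\deg P_{N-1}\le-\tau-2$.

If $N\ge2$, the multiplication maps $(\mathcal I_L/\mathcal I_L^2)\otimes P_j\to P_{j+1}$ are non-zero and all kill the class of $y$. They therefore factor through one quotient $\mathcal O_L(\alpha)$ of $\mathcal I_L/\mathcal I_L^2=2\mathcal O_L(-1)$. So $\alpha\ge-1$ and $\deg P_{j+1}\ge\deg P_j+\alpha$.

Suppose $\alpha=-1$. Then the quotient of $Q$ with pieces $P_0,P_1$ is a generically invertible sheaf on a planar double line. Both pieces have degree at most $N-\tau$. Lemma 4.1 gives $\tau\le3n/2+O(\sqrt n)$, a contradiction.

Hence $N=1$ or $\alpha\ge0$. In both cases the quotient $P_0$ of $\mathcal E_L$ has degree at most $-\tau-2$. So $\nu(E)\ge\tau+2+\varepsilon=\operatorname{reg}E$. ∎

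**Corollary 4.3.** *For every sufficiently large $c_2$ (even, if $c_1=-1$), the maximal regularity of a stable rank 2 vector bundle on $\mathbb P^3$ with Chern classes $c_1,c_2$ is $R'$.*

*Proof.* By Proposition A.1, the maximum of $\nu(E)$ is $R'=2c_2-O(\sqrt{c_2})$. By Theorem 4.2 with $\eta=1/4$, any bundle with $\operatorname{reg}E\ge R'$ has $\operatorname{reg}E=\nu(E)$. ∎

**Example 4.4.** The classical stable bundles with spectrum $(-a,\dots,a)$ and $c_2=2a+1$ are given by monads
$$\mathcal O(-a-1)\to\mathcal O(a)\oplus2\mathcal O\oplus\mathcal O(-a)\to\mathcal O(a+1).$$
Their module $H^1_*$ is a complete intersection of type $(1,a+1,a+1,2a+1)$, generated in degree $-a-1$. So $\operatorname{reg}E=(3c_2-1)/2$. The Koszul relations show that $E(2a+1)$ is globally generated, so $\nu(E)\le c_2$.

Thus the constant $3/2$ in Theorem 4.2 cannot be lowered. For $c_2=7$ and $c_2=9$ the regularity is $R+1$ and $R+2$, respectively. So the term $\lfloor r/m\rfloor$ in Theorem 3.5 cannot be omitted for all $c_2$.

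## Appendix A. Jumping lines of maximal order

We obtain both the bound for $\nu(E)$ and the extremal bundles from an elementary modification on the blow-up of a line.

**Proposition A.1.** *For $c_2\ge1$ (even, if $c_1=-1$) there is a stable bundle with $\nu(E)\ge R'$. If $m\ge2$, every stable bundle has $\nu(E)\le R'$.*

*Proof.* Let $X$ be the blow-up of $\mathbb P^3$ along a line $L$, with exceptional divisor $\Sigma\simeq L\times\mathbb P^1$ and hyperplane class $H$. Put $F:=H-\Sigma$. Then $X$ is a $\mathbb P^2$-bundle over $\mathbb P^1$ with fibre class $F$, and $H^3=H^2F=1$, $F^2=0$. The classes $H$ and $F$ are nef, and $H+F$ is very ample.

For $\mu=\kappa+c$ put
$$A:=\kappa H-\mu F=\mu\Sigma-cH,\qquad B:=-A-\Sigma .$$
We consider pairs of exact sequences
$$0\to\mathcal G\to\mathcal E_X\to\mathcal O_\Sigma(-kH)\to0,\qquad0\to\mathcal O(A)\to\mathcal G\to\mathcal I_Z(B)\to0,\tag{A.1}$$
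where $\mathcal E_X$ is the pullback of $\mathcal E$ and $Z$ is a locally complete intersection curve or is empty. They give $nH^2-kH\Sigma=c_2(\mathcal G)=AB+Z$. Intersecting with $H$ and $F$, and using adjunction, we get
$$\begin{gathered}Z\cdot H=n-\kappa^2-\kappa-c(2\kappa+1),\qquad Z\cdot F=n+\kappa^2+\kappa-k,\\ \omega_Z\simeq\mathcal O_Z(-(2\kappa+4)H+2\mu F).\end{gathered}\tag{A.2}$$

*The upper bound.* Let $m\geq2$ and let $L$ have order $k$. If $k\le e$, then $k+\varepsilon\le R-1$. Otherwise $L$ is bad, by Lemma 1.1. Let $\mu$ be the order along $L$ of the section $s$ of Lemma 1.2.

The quotient $\mathcal E_L\to\mathcal O_L(-k)$ defines the first sequence in (A.1). The section $s$ gives a map $\mathcal O(A)\to\mathcal E_X$ vanishing on no divisor. Its composite with the map to $\mathcal O_\Sigma(-kH)$ is zero, since $\kappa>-k$. This gives the second sequence.

Put $x:=\kappa+1-\varepsilon$. By (A.2),
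$$d-x(x+1)=Z\cdot H+(c-1+\varepsilon)(2\kappa+1)\ge0,$$
so $x\le m$. By (3.5), $k+\varepsilon=c_2+x(x-1-c_1)-Z\cdot F\le R$.

If $r=1$, equality would force $x=m$, $Z\cdot F=0$ and $Z\cdot H=1$. Then $Z$ would be a line with $\deg\omega_Z=-2\kappa-4$, which is impossible.

*The construction for $r\ne1$.* Take $c:=1-\varepsilon$, $\mu:=m$ and $\kappa:=m-c$. The strict transform $\ell$ of another line meeting $L$ has $\ell\cdot H=1$, $\ell\cdot F=0$ and conormal bundle $\mathcal O(-1)\oplus\mathcal O$.

A general surjection from this bundle onto $\mathcal O(2\kappa+2)$ defines a double structure on $\ell$. If $c_1=0$, a general surjection onto $\mathcal O(\kappa+1)$ defines a double structure which extends to a primitive triple structure [BF], because the obstruction lies in $H^1(\mathcal O_\ell(3\kappa+4))=0$.

In both cases the dualizing sheaf has degree $-2\kappa-4$ on $\ell$. Line bundles on these curves are determined by their restriction to $\ell$, since the graded pieces of the nilradical have no $H^1$.

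Write $r$ as a sum of 2's and 3's, using only 2's if $c_1=-1$, in which case $r$ is even. Let $Z$ be a corresponding general disjoint union of such curves. Then $Z\cdot H=r$, $Z\cdot F=0$, and $\omega_Z$ is as in (A.2). Each fibre of $\Sigma\to L$ meets $Z$ in at most one reduced point.

One has $H^2(\mathcal O_X(iH+jF))=0$ for $i\ge0$. This gives an exact sequence
$$0\to H^1(\mathcal O(A-B))\to\operatorname{Ext}^1(\mathcal I_Z(B),\mathcal O(A))\to H^0(\mathcal O_Z)\to0 .$$
Hence a general extension $\mathcal G$ is locally free. The same vanishing shows that $H^1(\mathcal O(A-B))$ surjects onto $H^1(\mathcal O_\Sigma(A-B))$. It therefore surjects onto $H^1(\mathcal O_f(-2m-1))$ for each fibre $f$ of $\Sigma\to L$.

**Claim.** *For a general extension, $\mathcal G_f\simeq\mathcal O_f\oplus\mathcal O_f(1)$ for every $f$.*

*Proof of the claim.* If $f$ misses $Z$, then $\mathcal G_f$ is an extension of $\mathcal O(m+1)$ by $\mathcal O(-m)$. It has another splitting type exactly when the associated $m\times(m+1)$ Hankel matrix drops rank. This happens in codimension 2, while the fibres form a one-parameter family.

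If $f$ is one of the finitely many fibres meeting $Z$, then $\mathcal G_f$ is an extension of $\mathcal O(m)$ by $\mathcal O(1-m)$. Adding an element of $H^1(\mathcal O(A-B))$ changes its class through the surjection $H^1(\mathcal O_f(-2m-1))\to H^1(\mathcal O_f(1-2m))$. So that class is general too. ◊

By the Claim, $\mathcal G_\Sigma$ has a quotient line bundle $\mathcal L$ of degree 0 on the fibres. The kernel of $\mathcal G(\Sigma)\to\mathcal L(\Sigma)$ is trivial on all fibres, so it descends to a bundle $\mathcal E$ on $\mathbb P^3$. We have recovered (A.1). By (A.2) and (3.5), $\mathcal E$ has the prescribed $c_2$ and $k+\varepsilon=R$.

The resulting section of $E(1)$ vanishes on a curve $Y\supset L$ of degree $d\ge2$, and $H^0(E)=H^0(\mathcal I_Y(1+c_1))$. This group is zero: when $c_1=0$, the condition $\omega_Y\simeq\mathcal O_Y(-2)$ prevents $Y$ from being planar. So $E$ is stable.

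*The construction for $r=1$.* Here $c_1=0$. Add a disjoint line to the curve $Y$ constructed for $r=0$, and apply the Serre correspondence. The restriction of $E(1)$ to $Y$ is still the normal bundle of $Y$, so $E_L$ is unchanged. The new bundle is stable and has $\nu(E)\ge R-1$. ∎

## Appendix B. Quotients on a planar double line

*Proof of Lemma 4.1.* Let $\bar Q$ be the given quotient and let $(h,x^2)$ be the ideal of $D$. For a general linear form $l$, the quadric cone $x^2+hl=0$ contains $D$. It contains no other component of the zero scheme of $s$, and $\bar Q$ is invertible near its vertex.

Let $\pi\colon\tilde S\to\mathbb P^3$ be the minimal resolution of this cone, $\Sigma$ the exceptional curve and $\tilde L$ the strict transform of $L$. Then $H=2\tilde L+\Sigma$, $H^2=2$, $H\cdot\Sigma=0$ and $\Sigma^2=-2$.

The sheaf $\tilde Q:=(\pi^*\bar Q)_{2\tilde L}$ is an extension of two line bundles on $\tilde L$. Compared with those of $\bar Q$, the quotient is unchanged and the subsheaf gains one in degree, at the vertex. So $\chi(\tilde Q)\le3-2t$, where $\chi$ is the constant term of the Hilbert polynomial.

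Let $w\tilde L+w'\Sigma$ be the divisorial part of the zero scheme of $\pi^*s$. Put $u:=w/2-c$, $y:=w'-w/2$ and $A:=uH+y\Sigma$. There is an exact sequence
$$0\to\mathcal O(A)\to\pi^*\mathcal E\to\mathcal I_Z(-A)\to0,\qquad\operatorname{length}Z=2n+2u^2-2y^2 .$$

Since $A\cdot\tilde L=u+y\ge-c>1-t$, the map $\mathcal O(A)\to\tilde Q$ is zero. So $\tilde Q$ is a quotient of $\mathcal I_Z(-A)$, and
$$3-2t\ge\chi(\mathcal O_{2\tilde L}(-A))-\operatorname{length}Z=2-2(u+y)-2n-2u^2+2y^2 .$$
Hence $2t\le2n+2u^2+2u+3/2$. It remains to show that $2u^2\le n$.

As $l$ is general, $w$ is the weighted order of $s$ at the generic point of $L$, where $x$ has weight 1 and $h$ has weight 2. In particular $w\ge c$. Substituting $h=z^2$ shows that the zero scheme of $s$ has length at least $w^2/2$ there. So $w^2/2\le n+c^2$.

If $u\ge0$, then $2u^2\le w^2/2-2c^2\le n$. If $u<0$, then $2u^2\le c^2/2\le n$. ∎
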